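\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{The scaling limit of the self-repelling random walk\\ with directed edges on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the self-repelling random walk with directed edges of T\'oth and Vet\H o. Around a large time $n$, with space scaled by $n^{1/2}$ and time by $n^{3/4}$, the walk converges to a stationary true self-repelling motion confined to $[-1,1]$, jointly with the fluctuations of its local time. We compute the limiting total variation distance from independence of past and future across a time gap $tn^{3/4}$. In particular, the diffusively rescaled positions at distinct times are asymptotically independent. We also find the exact almost sure size of the error in the triangular shape theorem, prove a local limit theorem at deterministic times which is uniform on all of $\Z$, and identify the limit of the walk on all intermediate scales.
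\end{abstract}

\section{Introduction}

The ``true'' self-avoiding walk of \cite{APP} prefers the neighbouring places where it has spent less time. For repulsion on the unoriented edges of $\Z$, T\'oth \cite{T95} proved Ray--Knight theorems with scaling exponent $2/3$. T\'oth and Werner \cite{TW} then built the \emph{true self-repelling motion} from coalescing Brownian motions. Convergence to this process was proved in \cite{NR} for a related lattice model and in \cite{KP} for the walk of \cite{T95}. This paper concerns the variant with repulsion on \emph{oriented} edges, introduced by T\'oth and Vet\H o \cite{TV}.

Fix a non-decreasing, non-constant function $w:\Z\to(0,\infty)$ and put
\[
p(x):=\frac{w(-x)}{w(x)+w(-x)},\qquad q(x):=1-p(x).
\]
The walk $X$ starts from $0$ and makes nearest neighbour steps. Write $\ell^\pm(n,k)$ for the number of its jumps from $k$ to $k\pm1$ among the first $n$ steps. Given the past, the next step is $+1$ with probability
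\[
p\big(\ell^+(n,X(n))-\ell^-(n,X(n))\big).
\]
We label unoriented edges by their midpoints $e\in\Z+\half$, and $\ell(n,e)$ denotes the number of crossings of $e$ up to time $n$. Every site is almost surely visited infinitely often \cite[Proposition 1]{TV}.

It was shown in \cite{TV} that the rescaled local time profile, taken at the inverse local times $T^\pm_{j,i}:=\min\{n:\ell^\pm(n,j)\ge i\}$, converges in probability to a deterministic triangle. That paper also contains a local limit theorem for the position at an independent geometric time. Three later papers went further.
\begin{itemize}
\item Mountford, Pimentel and Valle \cite{MPV} proved that $X(n)/\sqrt n$ is asymptotically uniform on $[-1,1]$. They did so through the lower bound in the local limit theorem, away from the ends of the range.
\item Mar\^ech\'e \cite{M24} proved that the fluctuations around the triangle, at one inverse local time, are Brownian.
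\item Mar\^ech\'e and Mountford \cite{MM} proved that the diffusively rescaled trajectory has no limit in the standard Skorokhod topology. They also showed that after time $T^\pm_{\fl{Ax},\fl{Ah}}$ the walk has a limit on space scale $\mu$ and time scale $\mu^{3/2}$, provided that $1\ll\mu\le A^{1/\alpha}$ for some $\alpha>1$. They did not identify this limit.
\end{itemize}
None of these results describes how the walk moves on the scale of its whole range. The general functional limit theorem of \cite{KMMP} does not apply: as its authors point out, its non-degeneracy assumption fails for this walk.

We give such a description. The guiding picture is that $\ell(n,e)+|e|$ behaves like the level of a liquid which the walker pours into a V-shaped well. At time $n$ the surface is about $2\sqrt n$ wide, and it is flat up to fluctuations of size $n^{1/4}$. Renewing these fluctuations therefore takes $n^{3/4}$ steps, and on that scale the sides of the well are vertical.

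Several tools are borrowed. The representation by independent Markov chains comes from \cite{T95,TV}. The parametrization of coalescing Brownian motions by area comes from \cite{TW}. Recovering a walk from the joint law of its Ray--Knight curves, with coalescence as the source of tightness, is the approach of \cite{KP,KMMP}. Other debts are recorded where they arise.

Section \ref{s:results} states the results. Section \ref{s:construction} sets up the representation and the estimates used in all the proofs. Sections \ref{s:flt}--\ref{s:meso} prove the five theorems in turn.

\section{The main results}\label{s:results}

The limits depend on $w$ through one constant. Let $\rho$ be the probability distribution on $\Z$ with
\[
\rho(x)=\rho(-1-x)=\rho(0)\prod_{i=1}^x\frac{w(-i)}{w(i)}\quad(x\ge0),
\qquad\text{and let}\qquad
\sigma^2:=\sum_{x\in\Z}(2x+1)^2\rho(x).
\]
Below, $B$ is a standard Brownian motion indexed by $[-1,1]$, and $\bar B:=\frac12\int_{-1}^1B$.

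\subsection{Limit theorem for the trajectory and the local time}

Take coalescing Brownian motions $\Gamma_z$ of variance $\sigma^2$, one from each point $z=(x,h)\in\Q^2$. Thus $\Gamma_z$ is defined on $[x,\infty)$ and $\Gamma_z(x)=h$. Following \cite{TW}, extend $\Gamma_z$ to the left by
\begin{equation}\label{dual}
\Gamma_z(x'):=\sup\{h'\in\Q:\Gamma_{(x',h')}(x)<h\},\qquad x'\in\Q,\ x'<x,
\end{equation}
and by continuity. Then $\Gamma_z$ is a two-sided Brownian motion through $z$. Put
\[
Q:=\{(x,h)\in\Q^2:|x|<1\},\qquad \cT(z):=\int_{-1}^1\Gamma_z(x')\,dx'.
\]

\begin{theorem}\label{t:flt}
\begin{enumerate}
\item[(i)] Almost surely there is a unique pair of continuous functions $\cX:\R\to[-1,1]$ and $\cH:\R\times[-1,1]\to\R$ such that
\[
\cX(\cT(z))=x,\qquad \cH(\cT(z),\cdot)=\Gamma_z|_{[-1,1]}\qquad\text{for all }z=(x,h)\in Q.
\]
\item[(ii)] Let $n_t:=n+\fl{tn^{3/4}}$, and let $\cH(t,x):=\cH(t,\pm1)$ for $\pm x>1$. For each $n$ the walk can be coupled with $(\cX,\cH)$ so that the following holds for all $t_0,\eps>0$. With probability tending to $1$, for all $|t|\le t_0$ and all edges $e$,
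\[
\big|n^{-1/2}X(n_t)-\cX(t)\big|\le\eps,
\]
and $\ell(n_t,e)$ lies between the two numbers
\begin{equation}\label{profile}
\Big(\sqrt n-|e|+n^{1/4}\big(\cH(t,e/\sqrt n)\pm\eps\big)\Big)_+ .
\end{equation}
\item[(iii)] The process $(\cX(t),\cH(t,\cdot)-t/2)_{t\in\R}$ is stationary. The variable $\cX(0)$ is uniform on $[-1,1]$ and independent of $\cH(0,\cdot)$, which has the law of $\sigma(B-\bar B)$.
\end{enumerate}
\end{theorem}

We call $\cX$ the \emph{stationary true self-repelling motion on $[-1,1]$}. Part (ii) also describes the range: $n^{-1/4}(\max_{m\le n_t}X(m)-\sqrt n)$ converges as a process to $\cH(t,1)$.

\subsection{Loss of memory and almost sure behaviour}

Let $\beta_n(t)$ be the total variation distance between the joint law of
\[
\big(X(m)\big)_{m\le n}\qquad\text{and}\qquad\big(X(m),\ell(m,\cdot)\big)_{m\ge n_t}
\]
and the product of their laws. It is non-increasing in $t$.

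\begin{theorem}\label{t:mix}
For every $t>0$,
\[
\lim_{n\to\infty}\beta_n(t)=\PP\Big(\max_{[-1,1]}(B-\bar B)>\frac{t}{2\sqrt2\,\sigma}\Big).
\]
Moreover, $\beta_n(t)\le Ce^{-ct^2}$ for $0\le t\le\log n$, where $C,c>0$ depend only on $w$.
\end{theorem}

\noindent{\bf Remark:} The law of this maximum is, up to scaling, the F-Airy distribution of Majumdar and Comtet \cite{MC}. By the theorem, past and future become independent if and only if the gap is much larger than $n^{3/4}$. In particular, for $0<t_1<\dots<t_k$ the variables $X(\fl{At_i})/\sqrt{At_i}$ converge as $A\to\infty$ to \emph{independent} uniform variables on $[-1,1]$.

\medskip
The next result is the sharp almost sure form of Theorem 1 of \cite{TV}.

\begin{theorem}\label{t:as}
Almost surely,
\[
\limsup_{n\to\infty}\frac{\sup_e|\ell(n,e)-(\sqrt n-|e|)_+|}{n^{1/4}\sqrt{\log n}}
=\limsup_{n\to\infty}\frac{X(n)-\sqrt n}{n^{1/4}\sqrt{\log n}}=\frac{\sigma}{\sqrt3}.
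\]
\end{theorem}

\subsection{Local limit theorems for the walker}

Let $\Phi$ denote the standard normal distribution function.

\begin{theorem}\label{t:llt}
There is $C<\infty$ such that, uniformly over all $k\equiv n\pmod2$,
\[
\sqrt n\,\PP(X(n)=k)=\Phi\bigg(\frac{\sqrt n-|k|}{\sigma\sqrt{2/3}\;n^{1/4}}\bigg)+O\big(n^{-1/4}\log^Cn\big).
\]
\end{theorem}

Compared with Theorem 2 of \cite{TV}, this removes the random time. Compared with \cite{MPV}, it adds the upper bound, a rate, and the profile at the ends of the range.

Finally, let $\cX^\infty$ be the continuous process on $[0,\infty)$ which equals $x$ at time $\int_\R(\Gamma_z-\Gamma_{(0,0)})$, for each $z=(x,h)\in\Q^2$ for which this time is non-negative. This is the true self-repelling motion on $\R$ with Brownian initial profile; see \cite[Section 10]{TW}, \cite{NR} and \cite{M26}.

\begin{theorem}\label{t:meso}
The process $\mu^{-1}\big(X(\tau+\fl{t\mu^{3/2}})-X(\tau)\big)$, $t\ge0$, converges in law to $\cX^\infty$, locally uniformly, in each of the following cases.
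\begin{enumerate}
\item[(i)] $\tau=T^\pm_{\fl{Ax},\fl{Ah}}$ with $x\in\R$ and $h>0$ fixed, and $1\ll\mu\ll A$.
\item[(ii)] $\tau=n$ and $1\ll\mu\ll\sqrt n$, and the walk is conditioned on $X(n)=k_n$, where $k_n\equiv n\pmod 2$ and $\limsup|k_n|/\sqrt n<1$.
\end{enumerate}
\end{theorem}

Part (i) identifies the limit found in \cite{MM} and removes the restriction on the scale.

\medskip
\noindent{\bf Remark on notation:} Positive constants $C,c$ may change from line to line. Throughout, $N$ is a large parameter and $L:=\lceil\log^2N\rceil$. A quantity, or an event, is \emph{negligible} if it, or its probability, is at most $Ce^{-cL}$. A union of polynomially many such events is again negligible. We write $O^*(\cdot)$ for a bound that holds up to a fixed power of $\log N$.

\section{The Ray--Knight representation}\label{s:construction}

We encode the walk by independent Markov chains, one for each site. Local time profiles are then obtained by composing independent monotone maps. We compare these maps with translation invariant ones and control the error near the ends of the range.

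\subsection{Auxiliary Markov chains}

Let $\xi$ be the chain on $\Z$ which moves from $x$ to $x+1$ with probability $p(x)$ and to $x-1$ with probability $q(x)$. We have $q(x)=p(-x)\ge\half+c$ for large $x$. So $\xi$ has a symmetric reversible distribution $\pi$ with exponential tails, and detailed balance gives
\[
\rho(x)=2\pi(x)p(x)=2\pi(x+1)q(x+1).
\]
By stationarity of $\pi$,
\begin{equation}\label{tight}
\PP(\xi(l)=x\mid\xi(0)=0)\le\pi(x)/\pi(0)\le Ce^{-c|x|}.
\end{equation}
For small $\gamma>0$, the function $e^{\gamma|x|}$ satisfies a geometric drift condition outside a finite set. By the Foster--Lyapunov argument \cite[Chapter 15]{MT}, two independent copies of $\xi$ started from points $x,x'$ of equal parity satisfy
\begin{equation}\label{meet}
\PP(\text{no meeting within $l$ steps})\le C\big(e^{\gamma|x|}+e^{\gamma|x'|}\big)e^{-cl}.
\end{equation}

\subsection{The basic construction}

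Let $\xi_k$, $k\in\Z$, be independent copies of $\xi$ started from $0$. We realize the walk by letting its $l$-th step out of $k$ be $\xi_k(l)-\xi_k(l-1)$. For $y\ge|k|$ put
\[
D_k(y):=\xi_k(y-|k|),\qquad u_k(y):=y-D_k(y),\qquad v_k(y):=y+D_k(y).
\]
We call $D_k$ the $k$-th \emph{column}. When $y$ increases by one, exactly one of $u_k,v_k$ increases, and it does so by $2$. Write $u_k^{-1}(h):=\min\{y:u_k(y)=h\}$, and define $v_k^{-1}$ likewise. Define the heights of edges and of sites by
\[
H(n,e):=\ell(n,e)+|e|-\half,\qquad Y(n,k):=|k|+\ell^+(n,k)+\ell^-(n,k).
\]
Induction on $n$ gives
\begin{equation}\label{HY}
\begin{split}
H(n,k-\half)&=u_k(Y(n,k))-\mathbf 1\{X(n)<k\},\\
H(n,k+\half)&=v_k(Y(n,k))-\mathbf 1\{X(n)>k\}.
\end{split}
\end{equation}
In particular, $Y(n,k)$ is within $\half$ of the average height of the two adjacent edges. By recurrence,
\[
Z(n):=\big(X(n),Y(n,X(n))\big)
\]
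is a bijection from $\Z_+$ onto the cone $\{(k,y):y\ge|k|\}$. Let $T$ be its inverse, and put $\Lambda_z:=H(T(z),\cdot)$.

If $j>X(n)$, then either $j$ is unvisited or the last step out of $j$ went to the left. Hence $Y(n,j)=u_j^{-1}(H(n,j-\half)+1)$. A symmetric statement holds for $j<X(n)$. For $h\equiv j+1\pmod 2$ we therefore introduce the non-decreasing maps
\[
F_j^+(h):=v_j\big(u_j^{-1}(h+1)\big),\qquad F_j^-(h):=u_j\big(v_j^{-1}(h+1)\big).
\]
For $z=(k,y)$ we obtain
\begin{equation}\label{rec}
\Lambda_z(k\pm\half)=y\pm D_k(y),\qquad
\Lambda_z(j\pm\half)=F^\pm_j\big(\Lambda_z(j\mp\half)\big)\quad\text{if }\pm(j-k)>0.
\end{equation}
A sequence of edge heights obtained by iterating the maps $F^+_j$ is a \emph{forward line}. One obtained from the maps $F^-_j$ is a \emph{backward line}. Also $Z(n+1)=\Theta(Z(n))$, where
\[
\Theta(k,y):=\begin{cases}
\big(k+1,\,u_{k+1}^{-1}(v_k(y)+1)\big)&\text{if }D_k(y+1)>D_k(y),\\
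\big(k-1,\,v_{k-1}^{-1}(u_k(y)+1)\big)&\text{otherwise.}
\end{cases}
\]

\subsection{Coupling}

Let $(\wt D_k(y))_{y\in\Z}$, $k\in\Z$, be independent stationary versions of $\xi$, conditioned to have $\wt D_k(y)\equiv k+y\pmod 2$. The law of this field is invariant under shifts $(a,b)$ with $a+b$ even. The formulas above, applied to $\wt D$, define $\wt u_k,\wt v_k,\wt F^\pm_j,\wt\Theta$, and $\wt\Lambda_z$ for all $z\in\Z^2$. Lines built from $\wt F_j^\pm$ are called \emph{stationary}.

\begin{lemma}\label{l:maps}
Let $h\equiv g\equiv j+1\pmod2$.
\begin{enumerate}
\item[(i)] $\wt F^\pm_j(h)-h$ has the law of $\zeta:=2\eta+1$, where $\eta$ has law $\rho$. This law is symmetric, with variance $\sigma^2$ and exponential tails.
\item[(ii)] The covariance $R(d)$ of $\wt F^+_j(h)$ and $\wt F^+_j(h+2d)$ satisfies $R(d)\to0$ as $d\to\infty$, and $\sup_{d\ge1}R(d)<\sigma^2$.
\item[(iii)] $\wt F_j^-(g)>h$ if and only if $g>\wt F^+_j(h)$.
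\end{enumerate}
\end{lemma}

\begin{proof}
(i) The event $\wt F_j^+(h)-h=2x+1$ says that $\wt D_j(h+x)=x+1$ and $\wt D_j(h+x+1)=x$. Its probability is $2\pi(x+1)q(x+1)=\rho(x)$. The symmetry $\wt D\mapsto-\wt D$ handles $\wt F^-_j$.

(ii) By the same description and \eqref{meet}, the increments at $h$ and $h+2d$ become independent as $d\to\infty$. Uniform integrability gives $R(d)\to0$. For each $d\ge1$ the two increments differ with positive probability, since a run of $d+1$ downward steps can make the two images equal. Hence $R(d)<\sigma^2$.

(iii) Let $y=\wt u_j^{-1}(h+1)$ and $y'=\wt v_j^{-1}(g+1)$. If $g>\wt v_j(y)$, then $y'>y$, so $\wt u_j(y')\ge h+1$. Otherwise $g+1\le\wt v_j(y)=\wt v_j(y-1)$ by parity. Then $y'\le y-1$, so $\wt u_j(y')\le h-1$.
\end{proof}

Thus $\wt\Lambda_z$ is a two-sided random walk with steps $\zeta$, apart from the jump $2\wt D_k(y)$ at $k$.

We couple $D_k$ with $\wt D_k$, independently for different $k$, by letting $D_k$ follow $\wt D_k$ after their first meeting. Let $\cG$ be the event that
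\[
D_j(y)=\wt D_j(y)\quad(|j|\le5N,\ y\ge|j|+L),\qquad |\wt D_j(y)|\le L\quad(|j|,|y|\le6N).
\]
Its complement is negligible by \eqref{meet}. On $\cG$ we have $\wt u_j^{-1}(h+1)>h-L$ for $|j|,|h|\le5N$, and the same holds for $\wt v_j^{-1}$. Consequently, on $\cG$,
\begin{equation}\label{agree}
\begin{split}
F^\pm_j(h)&=\wt F_j^\pm(h)\quad\text{if }|j|+2L\le h\le5N,\\
\Theta(k,y)&=\wt\Theta(k,y)\quad\text{if }|k|+4L\le y\le4N.
\end{split}
\end{equation}

\subsection{Hitting of $0$}

\begin{lemma}\label{l:wall}
Outside a negligible event the following holds for all $z=(k,y)$ with $|k|+L^2\le y\le2N$. For $|e|>4N$ we have $\ell(T(z),e)=0$. For $|e|\le4N$ we have $|\wt\Lambda_z(e)-y|\le\sqrt N\log N$ and
\begin{equation}\label{wall}
\big(\wt\Lambda_z(e)-|e|-3L^2\big)_+\le\ell(T(z),e)\le\big(\wt\Lambda_z(e)-|e|+3L^2\big)_+ .
\end{equation}
For $|e|\le y-2\sqrt N\log N$ we have $\Lambda_z(e)=\wt\Lambda_z(e)$.
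\end{lemma}

\begin{proof}
We first show that a small local time dies out quickly. Let $j\ge1$. If a forward line has local time $2m$ on the edge $j-\half$, then it has local time $2(m+\eta_j(m))$ on the edge $j+\half$. Here $\eta_j(m)$ is the value of $\xi_j$ after its $m$-th downward step. So $m$ evolves as a Markov chain absorbed at $0$. For $m\ge1$,
\[
\PP(\eta_j(m)=x)=\PP\big(\xi_j(2m+x-1)=x+1\big)\,q(x+1).
\]
This is at most $Ce^{-c|x|}$ by \eqref{tight}, and it tends to $\rho(x)$ as $m\to\infty$. The mean of $\rho$ is $-\half$. Hence there are $\gamma>0$ and $m_0$ with $\EE e^{\gamma\eta_j(m)}\le1-c$ for $m>m_0$. From each $m\le m_0$, absorption in one step has positive probability.

For small $\kappa>0$, the expectation of $(1+\kappa e^{\gamma m})\mathbf 1\{m>0\}$ therefore shrinks by a fixed factor in each step. Markov's inequality shows that, outside a negligible event, a chain started from $m\le2L$ stays below $L^2/2$ and is absorbed within $L^2$ steps. We assume this for all starting edges in $(0,4N)$, and symmetrically for backward lines to the left of $0$.

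Exponential Chebyshev bounds allow us to assume also that $\cG$ holds and that, for $|e|,|e'|\le4N$,
\[
|\wt\Lambda_z(e)-y|\le\sqrt N\log N,\qquad|\wt\Lambda_z(e)-\wt\Lambda_z(e')|\le4L+\half|e-e'|.
\]
For $e$ between $0$ and $k$ this gives $\wt\Lambda_z(e)-|e|\ge y-|k|-5L>3L$. Let $e_+$ be the first edge to the right of $k$ with $\wt\Lambda_z(e)-|e|<3L$. Then $e_+>0$ and $y-2\sqrt N\log N<e_+\le3N$. By \eqref{agree}, $\Lambda_z=\wt\Lambda_z$ between $k$ and $e_+$.

Beyond $e_+$, the local time is at most $L^2$ on the next $L^2$ edges and is zero afterwards. Moreover, $\wt\Lambda_z(e)-e$ is at most $7L$ beyond $e_+$, and at least $-2L^2$ on those $L^2$ edges. This proves the claims to the right of $k$. The left side is symmetric.
\end{proof}

Let $\Delta(n)$ be the least $a\ge0$ such that
\[
(\sqrt n-a-|e|)_+\le\ell(n,e)\le(\sqrt n+a-|e|)_+\qquad\text{for all }e.
\]
By \eqref{HY},
\begin{equation}\label{heights}
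\begin{aligned}
Y(n,j)&\ge\sqrt n-\Delta(n)-1&&\text{for all }j,\\
|j|\le Y(n,j)&\le\sqrt n+\Delta(n)+1&&\text{for all $j$ visited by time $n$.}
\end{aligned}
\end{equation}

\begin{cor}\label{c:shape}
Let $N=\sqrt n$ and $1\le t\le\log N$. Then $\PP(\Delta(n)>t\sqrt N)\le Ce^{-ct^2}$.
\end{cor}

\begin{proof}
Take $z=(0,y)$ with $y=\lceil N+t\sqrt N/2\rceil$. By Doob's inequality, with probability at least $1-Ce^{-ct^2}$, the conclusions of Lemma \ref{l:wall} hold and $\max_{|e|\le4N}|\wt\Lambda_z(e)-y|+3L^2\le t\sqrt N/4$. Since $\sum_e(a-|e|)_+=a^2+O(1)$, summing \eqref{wall} gives $T(z)\ge n$. Hence $\ell(n,e)\le\ell(T(z),e)\le(N+t\sqrt N-|e|)_+$. For the lower bound take $y=\fl{N-t\sqrt N/2}$.
\end{proof}

\section{Proof of Theorem \ref{t:flt}}\label{s:flt}

We prove joint convergence of the stationary lines and construct $\cH$ from their limits. We then prove tightness of the trajectory, and identify its limit at the times $\cT(z)$. In this section $N=\sqrt n$.

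\subsection{Convergence of the lines}

For $z=(x,h)$ put $z_N:=(\fl{Nx},\fl{N+h\sqrt N})$ and
\[
\Gamma^N_z(x'):=N^{-1/2}\big(\wt\Lambda_{z_N}(Nx')-N\big),
\]
with linear interpolation between edges.

\begin{lemma}\label{l:web}
$(\Gamma^N_z)_{z\in\Q^2}$ converges in law to $(\Gamma_z)_{z\in\Q^2}$, each coordinate locally uniformly.
\end{lemma}

\begin{proof}
Each coordinate is tight by Donsker's theorem. For the forward parts we use the martingale description of coalescing Brownian motions, as in \cite{NT}.

After their starting points, the forward parts are martingales in the filtration generated by the columns. The predictable covariation of two of them is $N^{-1}\sum_jR(d_j)$, where $2d_j$ is their unscaled distance on entering column $j$. These covariations are uniformly Lipschitz, so along a subsequence they converge jointly with the lines. Fourth moments are bounded. Hence the limit lines are Brownian motions of variance $\sigma^2$, are martingales in a common filtration, and have the limiting covariations.

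Since $R(d)\to0$, the covariation of two limit lines is constant on any interval where they differ. Since $\wt F_j^+$ is monotone, their difference does not change sign. Being a martingale, it stays at $0$ once it gets there. Now enumerate the lines, and continue each by an independent Brownian motion once it meets an earlier one. By L\'evy's theorem the resulting processes are independent Brownian motions. So the forward parts converge to coalescing Brownian motions.

Let $b$ be the backward part of $\Gamma_z^N$ in a subsequential joint limit, and let $(x',h')\in\Q^2$ with $x'<x$. By Lemma \ref{l:maps}(iii), forward and backward lines do not cross. So $\Gamma_{(x',h')}(x)<h$ implies $b(x')\ge h'$, and $\Gamma_{(x',h')}(x)>h$ implies $b(x')\le h'$. The event $\Gamma_{(x',h')}(x)=h$ has probability $0$. Thus $b$ is given by \eqref{dual}.
\end{proof}

Summing \eqref{wall} over $e$ shows that, jointly with this convergence,
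\begin{equation}\label{clock}
N^{-3/2}\big(T(z_N)-n\big)\Longrightarrow\cT(z),\qquad z\in Q.
\end{equation}

\subsection{The limiting profile}

Local times increase with time. By Lemmas \ref{l:wall} and \ref{l:web}, the functions $\Gamma_z$, $z\in Q$, are therefore totally ordered on $[-1,1]$. The law of $\cT(0,h)-2h$ does not depend on $h$, so $\cT(0,h)\to\pm\infty$ as $h\to\pm\infty$. Hence, for each $t_0$, the functions $\Gamma_z$ with $|\cT(z)|\le t_0$ are uniformly bounded on $[-1,1]$.

They are also equicontinuous. Fix $K$ and a rational $\eps\in(0,1)$. For rational $\delta>0$, consider the $O(1/\delta)$ points of $Q\cap(\delta\Z\times\eps\Z)$ with $|h|\le K+2$. The line through such a point moves by more than $\eps$ within horizontal distance $2\delta$ with probability at most $Ce^{-c\eps^2/\delta}$. So almost surely there is a $\delta$ for which none of them does. Any $\Gamma_z$ with $|\Gamma_z(x_0)|\le K$ is then trapped between two of these lines, and stays within $3\eps$ of $\Gamma_z(x_0)$ on the $\delta$-neighbourhood of $x_0$.

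Define on $[-1,1]$ the continuous functions
\[
\cH(t,\cdot):=\sup\{\Gamma_z:\cT(z)\le t\}\ \le\ \inf\{\Gamma_z:\cT(z)>t\},
\]
where $z$ ranges over $Q$. They are equal. Otherwise some $z=(x,h)\in Q$ would lie strictly between their graphs, and since $\Gamma_z(x)=h$, neither $\cT(z)\le t$ nor $\cT(z)>t$ could hold. Monotone convergence now gives
\[
\int_{-1}^1\cH(t,x)\,dx=t.
\]
Together with monotonicity in $t$ and equicontinuity in $x$, this makes $\cH$ jointly continuous. It also shows that $\cT(Q)$ is dense in $\R$, because $\cH$ would be constant in $t$ on a gap. Clearly $\cH(\cT(z),\cdot)=\Gamma_z$. Density gives the uniqueness in (i).

\subsection{Tightness of the trajectory}

\begin{lemma}\label{l:block}
There is $a>0$ such that the following holds for all large $r$. Start two stationary forward lines on the same edge, at distance $2\lceil a\sqrt r\rceil$. With probability at least $\half$, they coalesce within $r$ steps and the sum of their distances over these edges is at least $a^4r^{3/2}$.
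\end{lemma}

\begin{proof}
The distance $g_i$ after $i$ steps is a non-negative martingale whose increments have uniformly exponential tails. By Lemma \ref{l:maps}(ii), their conditional variance lies in $[c,4\sigma^2]$ while $g_i>0$. Let $\tau$ be the first $i$ with $g_i=0$ or $g_i\ge\sqrt r$. Optional stopping gives $\PP(g_\tau\ge\sqrt r)\le3a$ and
\[
c\,\EE(\tau\wedge r)\le\EE g_{\tau\wedge r}^2\le2\sqrt r\,g_0+o(1).
\]
The $o(1)$ accounts for the event $g_{\tau\wedge r}>2\sqrt r$, which needs an increment larger than $\sqrt r$. So coalescence fails with probability at most $Ca$. By Kolmogorov's inequality, $g_i\ge a\sqrt r$ for all $i\le a^3r$, except with probability $4\sigma^2a$. Now take $a$ small.
\end{proof}

We combine this lemma with the wedge argument familiar from the Brownian web \cite{SSS} and with a first moment bound.

Fix $t_0>0$, $\eps\in(0,1)$ and an integer $\nu$, and put $r=\fl{\eps N/(2\nu)}$. For $z=(k,y)$ in the cone, take $\nu$ consecutive blocks of $r$ sites in $[k+\eps N/4,\,k+3\eps N/4+1]$. Consider one block, with boundary edges $e_0<e_1$. Let $f$ and $f'$ be the stationary forward lines started on $e_0$ at heights $\Lambda_z(e_0)$ and $\Lambda_z(e_0)+2\lceil a\sqrt r\rceil$. Call the block \emph{good} if they behave as in Lemma \ref{l:block}. Given all columns to its left, a block is good with probability at least $\half$.

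Make the symmetric definition to the left of $k$. Call $z$ \emph{exceptional} if on one of the two sides no block is good. This has probability at most $2^{1-\nu}$.

Let $\mathcal A_K$ be the event that $\cG$ holds and that, whenever $|m-n|\le(t_0+1)N^{3/2}$,
\begin{itemize}
\item $Z(m)$ lies in the box $\{|k|\le N+K\sqrt N,\ |y-N|\le K\sqrt N\}$, and
\item $|H(m,e)-N|\le K\sqrt N$ for all $|e|\le N$.
\end{itemize}
Apply Corollary \ref{c:shape} at the two ends of this time interval. By monotonicity and \eqref{heights}, $\liminf_n\PP(\mathcal A_K)\to1$ as $K\to\infty$.

Assume $\mathcal A_K$. Suppose that $m<m'$ lie in this time interval, that $Z(m)$ is not exceptional, and that $X(m')\ge X(m)+\eps N$. The blocks to the right of $X(m)$ then lie in $\{|j|\le(1-\eps/5)N\}$, so \eqref{agree} applies to both profiles there. On a good block, $H(m,\cdot)=f$, while $b:=H(m',\cdot)$ is a stationary backward line. The walk has crossed $e_1$ between $m$ and $m'$, so $b(e_1)>f(e_1)=f'(e_1)$. By Lemma \ref{l:maps}(iii), $b>f'$ on the whole block. Therefore
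\[
m'-m=\sum_e\big(H(m',e)-H(m,e)\big)\ge a^4r^{3/2}\ge2\delta N^{3/2},
\]
where $\delta:=c(\eps/\nu)^{3/2}\le1$. The same bound holds for a displacement to the left.

Now suppose that $|X(m')-X(m)|\ge2\eps N$ for some $m,m'$ with $|m-n|\le t_0N^{3/2}$ and $0<m'-m<\delta N^{3/2}$. From each time in $(m-\delta N^{3/2},m]$, the walk moves by $\eps N$ in fewer than $2\delta N^{3/2}$ steps. So the box contains at least $\delta N^{3/2}$ exceptional points. Their expected number is at most $CK2^{-\nu}N^{3/2}$. The event in question thus has probability at most
\[
\PP(\mathcal A_K^c)+CK2^{-\nu}(\nu/\eps)^{3/2}.
\]
Let $n$, then $\nu$, then $K$ tend to infinity. This shows that the processes $\cX_n(t):=X(n_t)/N$ are tight for locally uniform convergence, with continuous limit points taking values in $[-1,1]$.

\subsection{Identification of the limit}

Let $(\cX,(\Gamma_z))$ be a subsequential limit of $(\cX_n,(\Gamma_z^N))$. Since $X(T(z_N))=\fl{Nx}$, \eqref{clock} gives $\cX(\cT(z))=x$ for all $z\in Q$. This proves existence in (i). By uniqueness, the whole sequence converges. We realize the convergence almost surely by Skorokhod's theorem.

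By Lemma \ref{l:wall}, with probability tending to $1$, $\ell(T(z_N),\cdot)$ satisfies the bounds \eqref{profile} with $t=\cT(z)$, for each fixed $z\in Q$ and $\eps>0$. Recall that $\cH$ is continuous and $\cT(Q)$ is dense. So there are a finite subset of $Q$ and a $\delta>0$ with the following property, with probability as close to $1$ as we wish. For every $|t|\le t_0$ the subset contains points $z,z'$ with
\[
\cT(z)<t-\delta,\qquad\cT(z')>t+\delta,\qquad\Gamma_{z'}-\Gamma_z\le\eps/2\ \text{ on }[-1,1].
\]
By \eqref{clock}, $T(z_N)\le n_t\le T(z'_N)$. Monotonicity of the local time now yields \eqref{profile}, and (ii) is proved.

For stationarity, apply (ii) with $n$ replaced by $n_s$, and note that $\sqrt{n_s}=N+s\sqrt N/2+O(1)$.

For the marginal law we use Fatou's lemma, in the manner of \cite{TV}. Let $\psi\ge0$ be continuous and compactly supported, with integral $1$. Let $\Psi$ be a continuous function on $\R\times C[-b,b]$ with values in $[0,1]$, where $b<1$. With $t_m=(m-n)N^{-3/2}$, consider
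\[
N^{-3/2}\sum_m\psi(t_m)\,\Psi\Big(\frac{X(m)}N,\ \frac{H(m,N\,\cdot\,)-N}{\sqrt N}-\frac{t_m}2\Big).
\]
By (ii) and stationarity, its expectation tends to $\EE\Psi(\cX(0),\cH(0,\cdot))$.

Index the sum by $Z(m)$ instead of $m$. It becomes an integral over $(x,h)$ of the term with $Z(m)=(x,h)_N$. For $|x|<1$, Lemma \ref{l:wall} and Donsker's theorem show that the expectation of this term tends to
\[
\EE\big[\psi\big(2h+2\sigma(\bar B-B(x))\big)\,\Psi\big(x,\sigma(B-\bar B)\big)\big].
\]
Integrating in $h$ and using Fatou's lemma, we get
\[
\EE\Psi(\cX(0),\cH(0,\cdot))\ge\frac12\int_{-1}^1\EE\Psi\big(x,\sigma(B-\bar B)\big)\,dx.
\]
The same inequality for $1-\Psi$ gives equality. This proves (iii).\qed

\section{Proof of Theorem \ref{t:mix}}\label{s:mix}

The idea is that a walk forgets everything that lies below its current profile. Put $N=\sqrt n$. Take two independent copies $D^\circ,D'$ of the field $D$, and let $X'$ be the walk driven by $D'$. Run $X$ with $D^\circ$ up to time $n$. For each $k$, let $D_k$ follow $D_k^\circ$ until the first $y\ge Y(n,k)$ with $D^\circ_k(y)=D'_k(y)$, and follow $D'_k$ from there on.

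Given the first $n$ steps, the unread parts of the columns $D^\circ_k$ are independent Markov chains, and switching does not change their law. So $X$, continued with the field $D$, has the correct law. The walk $X'$ is independent of $(X(m))_{m\le n}$.

If $Y(n,k)=|k|$, then $D_k=D'_k$. Use \eqref{tight}, \eqref{meet} and a union bound over all possible pairs $(k,Y(n,k))$. Outside a negligible event we get $D_k(y)=D'_k(y)$ for all $k$ and all $y\ge Y(n,k)+L$. Assume this, and assume also the event
\[
\mathcal E:=\big\{Y'(n_t,k)>Y(n,k)+L\ \text{ for all $k$ with }Y(n,k)>|k|\big\}.
\]
Let $z=Z'(n_t)$. In the field $D'$, the outcome of the recursion \eqref{rec} in column $k$ is determined by the values at heights $Y'(n_t,k)-1$ and $Y'(n_t,k)$, because $u'_k$ and $v'_k$ are monotone. For every $k$, the fields $D$ and $D'$ agree at these heights and above. Hence $\Lambda_z=\Lambda'_z$, and summing local times gives $T(z)=n_t$.

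At time $n_t$ the two walks thus have the same position, the same local times and the same unread instructions. They coincide from then on. The past of $X$ and the future of $X'$ have the product law, so
\begin{equation}\label{betaup}
\beta_n(t)\le\PP(\mathcal E^c)+Ce^{-cL}.
\end{equation}
Conversely, under the joint law the local time at $n_t$ dominates the local time at $n$. Hence
\begin{equation}\label{betalow}
\beta_n(t)\ge\PP\big(\ell'(n_t,e)<\ell(n,e)\text{ for some }e\big).
\end{equation}

For $8\le t\le\log n$ we have $\sqrt{n_t}=N+t\sqrt N/2+O(t^2)$. By \eqref{heights}, $\mathcal E$ holds for large $n$ if $\Delta(n)$ and $\Delta'(n_t)$ are at most $t\sqrt N/8$. So Corollary \ref{c:shape} and \eqref{betaup} give $\beta_n(t)\le Ce^{-ct^2}$.

Now fix $t$ and apply Theorem \ref{t:flt}(ii) to both walks, with independent limits $\cH$ and $\cH'$. Put $\chi:=\min_{[-1,1]}(\cH'(t,\cdot)-\cH(0,\cdot))$. The bounds \eqref{profile} hold on all edges, so \eqref{betaup} and \eqref{betalow} give
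\[
\PP(\chi<0)\le\liminf_n\beta_n(t)\le\limsup_n\beta_n(t)\le\PP(\chi\le0).
\]
By Theorem \ref{t:flt}(iii), $\chi$ has the law of $t/2-\sqrt2\,\sigma\max(B-\bar B)$.

It remains to see that this maximum has no atoms. Write $B(x)-\bar B=f(x)+\kappa x$, where $\kappa=(B(1)-B(-1))/2$ is Gaussian and independent of $f$. The maximum is a convex function of $\kappa$. It can be constant on an interval only if, for $\kappa$ inside that interval, it is attained at $x=0$. That event has probability $0$.\qed

\section{Proof of Theorem \ref{t:as}}\label{s:as}

Put $b(y):=\sigma\sqrt{y\log y}$, so that $\sqrt{2/3}\,b(\sqrt n)=\sigma n^{1/4}\sqrt{\log n}/\sqrt3$. Let $z=(k,y)$ with $N/2\le y\le2N$ and $y\ge|k|+L^2$. Write
\[
W:=\wt\Lambda_z-y,\qquad\bar W:=\frac1{2y}\sum_{|e|<y}W(e).
\]
Outside a negligible event, $W$ varies by $O^*(N^{1/4})$ over distances $O^*(\sqrt N)$. Summing \eqref{wall} gives $T(z)=y^2+2y\bar W+O^*(N)$, that is, $\sqrt{T(z)}=y+\bar W+O^*(1)$. So by \eqref{wall}, outside a negligible event,
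\begin{align}
\Delta(T(z))&\le\max_{|e|<y}|W(e)-\bar W|+O^*(N^{1/4}),\label{asup}\\
\ell(T(z),e)&\ge\sqrt{T(z)}-e+W(y-\half)-\bar W-O^*(N^{1/4})\qquad\text{for }e\ge\sqrt{T(z)}.\label{aslow}
\end{align}

Apart from the term $\wt D_k(y)$, the variable $W(e)-\bar W$ is a sum of independent copies of $\zeta$ with weights in $[-1,1]$. For $e=xy$ its variance is $\sigma^2y(1+3x^2)/6+O(1)$. This is largest at the two ends, where it is $\frac23\sigma^2y+O(1)$. For fixed $\lambda>0$ we obtain
\begin{equation}\label{moddev}
\begin{split}
\PP\big(\max_{|e|<y}|W(e)-\bar W|>\lambda b(y)\big)&\le N^{-3\lambda^2/4+o(1)},\\
\PP\big(W(y-\half)-\bar W>\lambda b(y)\big)&\ge N^{-3\lambda^2/4+o(1)}.
\end{split}
\end{equation}
For the first bound, use Chernoff's inequality on a grid of mesh $\delta y$. The oscillation of $W$ within a grid cell exceeds $\eps b(y)$ with probability at most $CN^{-c\eps^2/\delta}$, so we may let $\delta\to0$ and then $\eps\to0$. The second bound is the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} at speed $\log y$.

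\medskip\noindent\emph{Upper bound.} Let $\lambda>\lambda'>\lambda''>\sqrt{2/3}$. Suppose that $\Delta(n)>\lambda b(\sqrt n)$ for some $n\in[N^2,2N^2]$. Local times increase, so an excess persists forward in time and a deficit persists backward in time. Hence $\Delta(m)>\lambda b(\sqrt n)-\sqrt N$ for at least $N^{3/2}$ times $m$ with $|m-n|\le N^{3/2}$.

Outside a negligible event, the corresponding points $z=(k,y)=Z(m)$ have $y=\sqrt n+O^*(\sqrt N)$, by Corollary \ref{c:shape} and \eqref{heights}. They therefore satisfy $\Delta(T(z))>\lambda'b(y)$. At most $O^*(N)$ of them have $y<|k|+L^2$. By \eqref{asup} and \eqref{moddev}, the expected number of the other such points is at most $N^{2-3\lambda''^2/4+o(1)}$. By Markov's inequality, our supposition has probability at most $N^{1/2-3\lambda''^2/4+o(1)}$.

This is summable over $N=2^{i/2}$. So almost surely $\Delta(n)\le\lambda b(\sqrt n)$ for all large $n$, and this bounds both upper limits in the theorem.

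\medskip\noindent\emph{Lower bound.} Let $0<\lambda<\lambda'<\sqrt{2/3}$. For $y\in[N,2N]$, let $E_y$ be the event that some $m$ with $|\sqrt m-y|\le L\sqrt N$ satisfies
\[
\ell(m,e)\ge\sqrt m+\lambda b(y)-e\qquad\text{for all }e\ge\sqrt m.
\]
Applying \eqref{aslow} and \eqref{moddev} with $z=(0,y)$ gives $\PP(E_y)\ge N^{-3\lambda'^2/4+o(1)}$.

Let $y$ run through an arithmetic progression with step $\lceil L^2\sqrt N\rceil$. It has $N^{1/2-o(1)}$ terms in $[N,2N]$, and the corresponding time windows are at least $L^2N^{3/2}$ apart. By Theorem \ref{t:mix}, the events $E_y$ are independent up to a negligible error in total variation. So one of them occurs with probability tending to $1$. Hence, almost surely, this happens for infinitely many $N$.

On $E_y$, the local time at time $m$ deviates from the triangle by at least $\lambda b(y)-1$. Also $X(m')\ge\sqrt m+\lambda b(y)-1$ for some $m'\le m$, and then $X(m')-\sqrt{m'}\ge(\lambda-o(1))\,b(\sqrt{m'})$. This proves both lower bounds.\qed

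\section{Proof of Theorem \ref{t:llt}}\label{s:llt}

Put $N=\sqrt n$, $M=\fl{N/4}$ and $I=\{y:|y-N|\le2\sqrt N\log N\}$. By symmetry we take $k\ge0$. By Corollary \ref{c:shape} and \eqref{heights}, up to a negligible error,
\begin{equation}\label{sumy}
\PP(X(n)=k)=\sum_{y\in I,\ y\ge k}\PP(T(k,y)=n).
\end{equation}
We evaluate each term. As in \cite{MPV}, we use the joint law of the endpoint and the area of a random walk to separate the bulk from the ends of the profile.

\subsection{A Fourier estimate}

Let $\|\cdot\|$ be the distance to $\Z$. Since $\rho>0$ on $\Z$, we have $|\EE e^{2\pi i\theta\eta}|\le e^{-c\|\theta\|^2}$. We claim that for $|\alpha|,|\theta|\le\half$,
\begin{equation}\label{four}
\sum_{l=1}^M\|\alpha+l\theta\|^2\ge c\big(M\alpha^2+\min(M,M^3\theta^2)\big).
\end{equation}
Pair the terms $l$ and $l+d$, where $d=\min(\fl{M/2},\fl{1/(2|\theta|)})$. The triangle inequality bounds the sum below by $cM\|d\theta\|^2\ge c\min(M,M^3\theta^2)$. If $M|\theta|>|\alpha|/2$, this minimum is at least $M\alpha^2/4$. Otherwise every term is at least $\alpha^2/4$. This proves \eqref{four}.

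Let $\eta_1,\dots,\eta_M$ be independent with law $\rho$. Put $S_0=\sum_l\eta_l$, $S_1=\sum_ll\eta_l$ and $P(s,a)=\PP(S_0=s,S_1=a)$. Fourier inversion and \eqref{four} give
\begin{equation}\label{smooth}
P(s,a)\le CN^{-2},\qquad|P(s,a)-P(s,a')|\le C|a-a'|N^{-7/2}.
\end{equation}

\subsection{Local estimates for the inverse local times}

Let $z=(k,y)$. For $j\ne k$, let $\zeta_j$ be the increment of $\wt\Lambda_z$ at $j$ in the direction away from $k$. Let $c_j$ be the number of edges $|e|<N$ that lie beyond $j$ as seen from $k$. Put $\zeta_k=\wt D_k(y)$. Let $c_k$ be the number of edges $|e|<N$ to the right of $k$, minus the number to the left. Then
\begin{equation}\label{G}
G:=\sum_{|e|<N}\big(\wt\Lambda_z(e)-|e|+\half\big)=n+2N(y-N)+\sum_jc_j\zeta_j+O(N),
\end{equation}
where the $O(N)$ term is deterministic. For $0\le r\le M$ put
\[
U:=\sum_{|j-k|\le r}c_j\zeta_j,\qquad V:=\sigma^2\sum_{|j-k|>r}c_j^2\asymp N^3.
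\]
Let $\varphi_V$ be the centred normal density with variance $V$.

\begin{lemma}\label{l:local}
Let $k\equiv n\pmod2$, $y\in I$ and $y\ge k\ge0$. The following estimates hold uniformly.
\begin{enumerate}
\item[(i)] $\PP(T(z)=n)=O^*(N^{-3/2})$.
\item[(ii)] If $y\ge k+L^2$, and $\Psi\in[0,1]$ is a function of the columns $\wt D_j$ with $|j-k|\le r$, then
\[
\EE\big[\Psi;\,T(z)=n\big]=\EE\big[\Psi\cdot2\varphi_V(2N(y-N)+U)\big]+O^*(N^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=\{-2M,\dots,-M-1\}$, and let $\mathcal O$ be the $\sigma$-field generated by the pairs $(D_j,\wt D_j)$ with $j\notin J$. Modify \eqref{rec} by using $\wt F_j^-$ in place of $F^-_j$ for $j\in J$. Let $T'$ be the total local time of the resulting profile, with $T'=\infty$ if the local time is negative on leaving $J$.

The increments in $J$ are independent copies of $2\eta+1$, independent of $\mathcal O$. The rest of the profile depends on them only through their sum. Numbering them from left to right, we get
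\[
T'=2S_1+f_1(S_0),
\]
where $f_1$ is an $\mathcal O$-measurable random function whose finite values have the parity of $n$. Outside a negligible event, $|S_0+M/2|\le\sqrt N\log N$.

(i) On $\cG\cap\{\Delta(n)\le\sqrt N\log N\}$, the equality $T(z)=n$ implies $T'=n$, by \eqref{agree}. Condition on $\mathcal O$ and sum the first bound in \eqref{smooth} over the $O^*(\sqrt N)$ relevant values of $S_0$.

(ii) By Lemma \ref{l:wall}, outside a negligible event we have $T(z)=T'$ and $|T(z)-G|=O^*(N)$, and $\Lambda_z$ and $\wt\Lambda_z$ enter $J$ at the same height. In that case $G=2S_1+f_2(S_0)$, with $f_2$ also $\mathcal O$-measurable. The parity of $G$ is deterministic; let $n'\in\{n,n+1\}$ have this parity.

Condition on $\mathcal O$. At negligible cost we may restrict $S_0$ to the $\mathcal O$-measurable set of $s$ with $|s+M/2|\le\sqrt N\log N$ and $|f_1(s)-f_2(s)|=O^*(N)$. For each such $s$, \eqref{smooth} gives
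\[
\Big|P\Big(s,\frac{n-f_1(s)}2\Big)-P\Big(s,\frac{n'-f_2(s)}2\Big)\Big|=O^*(N^{-5/2}).
\]
Since $\Psi$ is $\mathcal O$-measurable, summing over $s$ yields
\[
\EE[\Psi;T(z)=n]=\EE[\Psi;G=n']+O^*(N^{-2}).
\]

The sum $G_1=\sum_{|j-k|>r}c_j\zeta_j$ is independent of $(\Psi,U)$ and takes values in a coset of $2\Z$. The $c_j$ with $j\in J$ are consecutive integers. So by \eqref{four}, $\EE e^{\pi i\theta G_1}$ is negligible for $N^{-3/2}\log N\le|\theta|\le\half$. For smaller $|\theta|$ it equals $\exp(-\pi^2\theta^2V/2+O(N^5\theta^4))$, because $\zeta$ is symmetric. Fourier inversion gives
\[
\PP(G_1=a)=2\varphi_V(a)+O^*(N^{-5/2})
\]
on that coset. Insert \eqref{G} and use $|\varphi_V'|\le CN^{-3}$.
\end{proof}

\subsection{Summation}

If $k>N+2\sqrt N\log N$, both sides in Theorem \ref{t:llt} are negligible. Otherwise apply Lemma \ref{l:local} with $r=0$ and $\Psi=1$. Then $\EE|U|=O(N)$, so $U$ can be dropped. The sum \eqref{sumy} has $O^*(\sqrt N)$ terms, and at most $L^2$ of them need part (i). Hence
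\begin{align*}
\PP(X(n)=k)&=\sum_{y\ge k}2\varphi_V\big(2N(y-N)\big)+O^*(N^{-3/2})\\
&=\frac1N\,\Phi\Big(\frac{2N(N-k)}{\sqrt V}\Big)+O^*(N^{-3/2}).
\end{align*}
If $k<N-2\sqrt N\log N$, this value of $\Phi$ and the one in the theorem both equal $1$ up to a negligible error. If $|k-N|\le2\sqrt N\log N$, then $V=\frac83\sigma^2N^3(1+O^*(N^{-1/2}))$. Since $x\Phi'(x)$ is bounded, the two values then differ by $O^*(N^{-1/2})$.\qed

\section{Proof of Theorem \ref{t:meso}}\label{s:meso}

The stationary field does not depend on $N$. We can therefore study it on scale $\mu$ by placing it in a well of width comparable to $\mu$ and applying Theorem \ref{t:flt}.

\begin{lemma}\label{l:orbit}
Let $y_*$ be an integer-valued function of $\wt D$, and let $\wt X(i)$ be the first coordinate of $\wt\Theta^{\,i}(0,y_*)$. Then $\mu^{-1}\wt X(\fl{t\mu^{3/2}})$ converges in law to $\cX^\infty$ as $\mu\to\infty$.
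\end{lemma}

\begin{proof}
Let $K$ be a perfect square. Define $\cX^K$ as in Theorem \ref{t:flt}(i), with the interval $[-K,K]$ and the clock $\int_{-K}^K(\Gamma_z-\Gamma_{(0,0)})$. By Brownian scaling, it has the law of $t\mapsto K\cX(\cT(0,0)+K^{-3/2}t)$.

Fix $t_0$. The lines $\Gamma_{(0,0)}$ and $\Gamma_{(0,h)}$ coalesce on both sides, and for large $h$ the bounded region between them has area greater than $t_0$. Let $K$ be so large that this region lies in $\{|x|<K/4\}$. The rational points with clock value in $(0,t_0]$ then lie in this region, and their clock values do not depend on $K$. So almost surely, for all large $K$, the process $\cX^K$ coincides with $\cX^\infty$ on $[0,t_0]$ and stays in $[-K/4,K/4]$ there.

Put $N=2\fl{K\mu/2}$ and $n=N^2$. Shifting the field upward by $N$, we may start the orbit from $z_*=(0,N+y_*')$, where $y_*'$ has the law of $y_*$. The function $T(0,\cdot)$ is increasing, and $\EE[\cT(0,h)-\cT(0,-h)]=4h$. So \eqref{clock} gives $N^{-3/2}(T(z_*)-n)\Rightarrow\cT(0,0)$, jointly with the convergence in Theorem \ref{t:flt}. The walk after time $T(z_*)$, rescaled by $\mu$, thus converges to $\cX^K$.

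By \eqref{agree} and Corollary \ref{c:shape}, outside a negligible event the walk follows the orbit during these $t_0\mu^{3/2}$ steps, as long as it stays in $[-N/2,N/2]$. Let $\mu\to\infty$ and then $K\to\infty$.
\end{proof}

\noindent\emph{Proof of (i).} By symmetry consider $\tau=T^+_{j,i}$, with $j=\fl{Ax}$ and $i=\fl{Ah}$. Put $N=|j|+2i$. By \eqref{HY},
\[
Z(\tau)=\big(j+1,\,u_{j+1}^{-1}(N-1)\big),
\]
and on $\cG$ we may replace $u$ by $\wt u$. The shift by $(j+1,N-1)$ preserves the law of $\wt D$. So Lemma \ref{l:orbit}, with $y_*=\wt u_0^{-1}(0)$, applies to the $\wt\Theta$-orbit of this point.

By Lemma \ref{l:wall}, Corollary \ref{c:shape} and \eqref{heights}, outside a negligible event the second coordinate of $Z$ is $N+o(N)$ during the next $t_0\mu^{3/2}$ steps. The orbit moves horizontally by $o(N)$ in probability, while $N-|j|\ge cN$. So by \eqref{agree} the walk follows the orbit with probability tending to $1$.

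\medskip\noindent\emph{Proof of (ii).} Put $N=\sqrt n$ and $k=k_n$, and assume $k\ge0$ by symmetry. Choose $\delta\in(0,1/5)$ with $k\le(1-2\delta)N$ for large $n$, and let $r=\fl{\delta N}$. Let $\Psi$ be a uniformly continuous functional of paths on $[0,t_0]$, with values in $[0,1]$.

Let $\Psi_y$ be its value on the centred and rescaled $\wt\Theta$-orbit of $(k,y)$. We set $\Psi_y=0$ if the orbit reaches horizontal distance $r$ within $t_0\mu^{3/2}$ steps. Then $\Psi_y$ depends only on the columns within distance $r$ of $k$. Define $\Psi^X$ in the same way from the walk after time $n$.

By \eqref{agree} and Corollary \ref{c:shape}, $\Psi^X=\Psi_y$ on $\{T(k,y)=n\}$, outside a negligible event. So Lemma \ref{l:local}(ii) gives
\[
\EE[\Psi^X;X(n)=k]=\sum_{y\in\Z}\EE\big[\Psi_y\cdot2\varphi_V(2N(y-N)+U)\big]+o(1/N).
\]
The added terms with $y\notin I$ are negligible, since $|U|\le N^{3/2}\log N$ outside a negligible event.

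The law of $(\Psi_y,U)$ depends only on the parity of $y$. For every real $u$, the sum of $2\varphi_V(2N(y-N)+u)$ over one parity class is $1/(2N)+O(N^{-3/2})$. The right side is therefore
\[
\frac{\EE\Psi_0+\EE\Psi_1}{2N}+o(1/N).
\]
Since $r/\mu\to\infty$, Lemma \ref{l:orbit} shows that both expectations tend to $\EE\Psi(\cX^\infty)$. Divide by $\PP(X(n)=k)\sim1/N$. The case $\Psi=1$ shows that the truncation at distance $r$ has no effect in the limit.\qed

\end{document}
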